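\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\DD}{\mathbb D}
\newcommand{\cT}{\mathcal T}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bK}{\mathbf K}
\newcommand{\EE}{\mathbb E}

\begin{document}

\title{Promotion and the scaling limit of webs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a uniformly random irreducible $A_2$ web converges, after
rescaling, to a random nonpositively curved disk. This disk is a rank two
counterpart of the continuum random tree, and its metric comes from a
holomorphic cubic differential with simple zeros. Promotion converges to a
circle action on Brownian excursions which rotates the disk. We also show that
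a web with $3n$ boundary vertices has on average
$(3\sqrt3/\pi+o(1))\,n\log n$ internal vertices.
\end{abstract}

\maketitle

\section{Introduction}

We start by fixing notation; background on tableaux can be found in \cite{St}.
Let $T$ be a standard Young tableau of rectangular shape, with $b$ rows and $n$
columns, and put $N=bn$. If the entries $1,\dots,k$ occupy the shape $\lambda$,
set
\[
Z_T(k/N)=(\lambda_1-\lambda_2,\dots,\lambda_{b-1}-\lambda_b).
\]
Linear interpolation gives a closed path $Z_T$ in the orthant
$[0,\infty)^{b-1}$, and this path determines $T$. The \emph{promotion} $p(T)$
is obtained by deleting the entry $1$, rectifying by jeu de taquin, lowering
all entries by one and writing $N$ in the vacant corner. On rectangles $p^N$ is
the identity \cite{H}.

For two and three rows, promotion is the rotation of a planar picture. In this
paper we determine what the three-row picture looks like for a typical large
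tableau. We will use the following known limit of the path $Z_T$.

\begin{theorem}[\cite{DW}; for $b=3$ see also \cite{KMSW}]\label{thm:walk}
Fix $b$ and let $T_n$ be a uniformly random $b$ by $n$ standard tableau. Then
$n^{-1/2}Z_{T_n}$ converges in distribution, for the uniform norm, to the
Brownian excursion $\bZ$ of duration one in the orthant whose covariance matrix
is the Cartan matrix of type $A_{b-1}$.
\end{theorem}

The path $\bZ$ lies in the open orthant at all times in $(0,1)$. On a compact
subinterval of $(0,1)$, the law of its increments is absolutely continuous with
respect to that of Brownian motion with the same covariance.

The case $b=2$ is the model for what follows. Here $T$ corresponds to a
noncrossing matching, whose dual graph is a plane tree with contour function
$Z_T$. Promotion moves the root of the tree one step along the contour. By a
theorem of Aldous \cite{A}, the tree rescaled by $n^{-1/2}$ converges to the
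continuum random tree, and promotion becomes the invariance of that tree under
a change of root.

For $b=3$ the matchings are replaced by Kuperberg's irreducible $A_2$ webs
\cite{K}, which are in bijection with tableaux \cite{KK}. The dual of the web
of $T$ is a contractible complex $\Delta(T)$ of triangles, and we make each
triangle equilateral with unit sides. Irreducibility says that at least six
triangles meet at each interior vertex, so $\Delta(T)$ is a CAT(0) space
\cite{FKK}. Its boundary is traced at constant speed by a loop
$\gamma_T\colon\mathbb R/\mathbb Z\to\Delta(T)$ of $N$ edges. The theorem of
Petersen, Pylyavskyy and Rhoades \cite[Theorem 2.5]{PPR} says that
\begin{equation}\label{eq:ppr}
\Delta(p(T))=\Delta(T),\qquad \gamma_{p(T)}(t)=\gamma_T(t+1/N).
\end{equation}

We say that compact metric spaces with loops $(M_n,\gamma_n)$ \emph{converge}
to $(M,\gamma)$ if there are correspondences between $M_n$ and $M$ that contain
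all pairs $(\gamma_n(t),\gamma(t))$ and whose distortions tend to zero. This
implies Gromov--Hausdorff convergence. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $T_n$ be a uniformly random standard tableau of shape $(n,n,n)$. Then
$(n^{-1/2}\Delta(T_n),\gamma_{T_n})$ converges in distribution to a random
compact metric space with a loop, $(\bK,\gamma)$. Almost surely:
\begin{enumerate}
\item $\bK$ is a CAT(0) space homeomorphic to a closed disk, and $\gamma$ is a
homeomorphism onto its boundary.
\item The interior of $\bK$ is locally Euclidean except at infinitely many
isolated cone points, each of angle $8\pi/3$. It is a Riemann surface, and its
metric is $|\varphi|^{2/3}$ for a holomorphic cubic differential $\varphi$ with
simple zeros at these points.
\item $\bK$ has Hausdorff dimension two and infinite area.
\end{enumerate}
Convergence also holds for the graph distance on $\Delta(T_n)$. The limit is
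then the same disk with a bi-Lipschitz equivalent metric.
\end{theorem}

Thus the passage from two rows to three turns a tree into a surface. We
construct $\bK$ explicitly from $\bZ$. The construction singles out the point
$\gamma(0)$, but by \eqref{eq:ppr} the law of the result does not depend on
this point. The corresponding symmetry of $\bZ$ exists for any number of rows.

\begin{theorem}\label{thm:flow}
For every $b\ge2$, formula \eqref{eq:flow} below defines a continuous action
$(\Theta_t)_{t\in\mathbb R/\mathbb Z}$ on a set of paths carrying the law of
$\bZ$, and this action preserves that law. The promotion orbit
$\big(n^{-1/2}Z_{p^{\lfloor Nt\rfloor}(T_n)}\big)_t$ converges in distribution
to $(\Theta_t\bZ)_t$, uniformly in $t$. If $b=3$, then for each $t$ the disk
constructed from $\Theta_t\bZ$ is almost surely $(\bK,\gamma(t+\cdot))$.
\end{theorem}

The infinite area of $\bK$ has a discrete counterpart.

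\begin{theorem}\label{thm:count}
The average number of internal vertices of an irreducible $A_2$ web with $3n$
boundary vertices, all of them sources, is
$\big(\tfrac{3\sqrt3}{\pi}+o(1)\big)\,n\log n$.
\end{theorem}

The closest earlier work that we know is that of Kogan \cite{Ko}, who used
Tymoczko's arc diagrams \cite{T} to find the limiting frequencies of the faces
of a random web. We start from the same diagrams but study the global metric,
for which we know of no earlier limit theorem. Our limit space is modelled on
Guirardel's core of a pair of trees \cite{G}. The use of laminations together
with Moore's theorem follows Le Gall and Paulin \cite{LP}. The excursion $\bZ$
also encodes the limit of bipolar-oriented triangulations \cite{KMSW}, where
its two trees are glued to each other to form a sphere. Here they are made to
cross. The relation between cubic differentials and $A_2$ geometry is familiar
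in the deterministic setting; see \cite{LTW}.

The paper is organized in the following way. In Section \ref{sec:webs} we
attach a metric space to every closed path in the quadrant, show that $Z_T$
gives $\Delta(T)$, and state a deterministic continuity theorem. Section
\ref{sec:proof} proves that theorem and Theorem \ref{thm:main}. Section
\ref{sec:prom} treats promotion and proves Theorems \ref{thm:flow} and
\ref{thm:count}. Section \ref{sec:concl} lists what remains open.

\section{$A_2$-webs and pairs of trees}\label{sec:webs}

An \emph{$A_2$-web} is a directed planar graph in a disk in which every
internal vertex is a trivalent source or sink. In this paper the boundary
vertices are sources of degree one. A web is \emph{irreducible} if it has no
closed components and all its internal faces have at least six sides.

Let $T$ have shape $(n,n,n)$, and place $1,\dots,N$ around a circle. Read the
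second row in increasing order, and join each entry by a \emph{first chord} to
the largest smaller entry of the first row that has not yet been used. Join the
third row to the second in the same way by \emph{second chords}. Orient every
chord towards its end in the second row.

\begin{theorem}[\cite{T}]\label{thm:arcs}
The web of $T$ is obtained from its chords as follows. At each entry of the
second row, let the two chords end at an internal sink, joined to the boundary
by a new edge. Replace each crossing by a sink that receives the two incoming
strands and a source that emits the two outgoing strands, joined by a new edge.
\end{theorem}

We now give a version of this construction for continuous paths. Identify
$\mathbb R/\mathbb Z$ with the boundary of the closed disk $\DD$. Let
$x\colon[0,1]\to[0,\infty)$ be continuous with $x(0)=x(1)=0$, and put
\[
d_x(s,t)=x(s)+x(t)-2\min_{[s,t]}x\qquad(s\le t).
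\]
The classes of the relation $d_x=0$ are the \emph{$x$-classes}. They are the
points of a compact real tree $\cT_x$ with metric $d_x$, and $x$ descends to
the height above the root.

Distinct classes do not interlace, so their convex hulls are disjoint. These
hulls cover $\DD$. Indeed, given $z\in\DD$, take a shortest interval $[s,t]$
with $d_x(s,t)=0$ such that $z$ is in the hull of the arc $[s,t]$. If $z$ were
not in the hull of the class of $s$, an excursion of $x$ above a slightly
higher level would give a shorter interval. Collapsing the hulls therefore
defines a map $\pi_x\colon\DD\to\cT_x$. It is continuous because a Hausdorff
limit of classes is contained in a class.

\begin{definition}
Let $Z=(x,y)$ be a continuous path in the quadrant with $Z(0)=Z(1)=0$. The
\emph{core} $K(Z)\subset\cT_x\times\cT_y$ is the image of the map
$(\pi_x,\pi_y)$. Its \emph{loop} $\gamma$ is the restriction of this map to the
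circle.
\end{definition}

The \emph{median} of three points of a tree is the point common to the three
arcs between them. In a product of trees we take medians coordinatewise.

\begin{lemma}\label{lem:core}
Let $K=K(Z)$.
\begin{enumerate}
\item Any two points of $K$ are joined in $K$ by a path whose two coordinates
run monotonically along arcs.
\item For $c\in\cT_y$, the slice $\{a:(a,c)\in K\}$ is the subtree spanned by
the image under $\pi_x$ of the class $c$, and likewise with $x$ and $y$
exchanged. In particular, if $K$ contains the four corners of a product of two
arcs, it contains the product.
\item $K$ is the set of medians of triples of points of $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fibers of $\pi_x$ are convex, so the image of a straight segment never
returns to a point that it has left. In a tree such a path runs monotonically
along an arc. This gives (1). It also gives (2), since each point of the hull
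of a class lies in a triangle with vertices in the class.

If $(a,c)\in K$, then by (2) the point $a$ lies between $\pi_x(s)$ and
$\pi_x(t)$ for some $s,t$ in the class $c$. For $u$ in the class $a$, the
median of $\gamma(s),\gamma(t),\gamma(u)$ is $(a,c)$. Conversely, let $(a,c)$
be the median of three points $\gamma(s),\gamma(t),\gamma(u)$. The convex sets
$\pi_x^{-1}(a)$ and $\pi_y^{-1}(c)$ each meet all three sides of the triangle
$stu$, so they intersect.
\end{proof}

Next we put a metric on $K$. Let $\omega=e^{i\pi/3}$ and define
\[
h\colon K\to\mathbb C,\qquad h(a,c)=x(a)+y(c)\,\omega .
\]
Let $\|\cdot\|$ be either the Euclidean norm or the \emph{hexagonal} norm,
whose unit ball has the sixth roots of unity as vertices. The \emph{length} of
a path $\sigma$ in $K$ is the length of $h\circ\sigma$, and $d(P,Q)$ is the
infimum of the lengths of paths from $P$ to $Q$.

A path $\alpha$ in $\cT_x$ covers the arc between its ends, so
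\begin{equation}\label{eq:tree}
d_x(\alpha(t),\alpha(t'))\le
x(\alpha(t))+x(\alpha(t'))-2\min_{[t,t']}x\circ\alpha .
\end{equation}
Both norms satisfy $\frac12(|u|+|v|)\le\|u+v\omega\|\le|u|+|v|$. Writing
$\rho=d_x+d_y$, we get from \eqref{eq:tree} and Lemma \ref{lem:core}(1) that
\begin{equation}\label{eq:lip}
\tfrac12\rho\le d\le\rho .
\end{equation}

\begin{proposition}\label{prp:dual}
With the Euclidean norm, $(K(Z_T),d,\gamma)$ is isometric to
$(\Delta(T),\gamma_T)$. With the hexagonal norm, $d$ restricts to the graph
distance on the vertices of $\Delta(T)$.
\end{proposition}

\begin{proof}
Rescale time so that step $k$ occupies $[k-1,k]$, and put boundary vertex $k$
at $k-\frac12$. The edges of $\cT_x$ correspond to first chords. For the chord
$(i,j)$, the preimage of the open edge is the band of chords from $i-1+\xi$ to
$j-\xi$, where $\xi\in(0,1)$ is the height along the edge. In the same way the
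second chords give bands, with a coordinate $\eta$.

Consider a first band and a second band. If their chords have four distinct
ends, the bands are disjoint or cross completely, as the chords do. A crossing
contributes the square $0\le\xi,\eta\le1$ to $K$. If the chords are $(i,j)$ and
$(j,k)$, then the chords at heights $\xi$ and $\eta$ meet exactly when
$j-1+\eta\le j-\xi$. This contributes the triangle $\xi+\eta\le1$. By Lemma
\ref{lem:core}, $K$ is the union of these closed cells.

The chords of $T$ are the middle chords of the bands. The regions they cut out
are convex, so each region is determined by a vertex of $\cT_x$ and a vertex of
$\cT_y$. Hence $K$ is the complex dual to the chord diagram, with a square for
each crossing and a triangle for each entry of the second row.

The edge inserted at a crossing in Theorem \ref{thm:arcs} separates the two
regions that lie on the same side of both oriented chords. First and second
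chords run in opposite directions, so these regions are the corners
$(\xi,\eta)=(1,0)$ and $(0,1)$. The map $h$ sends the square to a rhombus, and
this diagonal cuts the rhombus into two unit equilateral triangles. The
triangle $\xi+\eta\le1$ is also sent to a unit equilateral triangle. This
proves the first claim.

For the second, edges have hexagonal length one. Conversely, a function on
vertices that changes by at most one along edges extends affinely to a function
that is $1$-Lipschitz for the hexagonal norm.
\end{proof}

\begin{example}
If $T$ has rows $12$, $34$, $56$, the first chords are $(2,3)$, $(1,4)$ and the
second chords are $(4,5)$, $(3,6)$. There is one crossing. So $K(Z_T)$ consists
of a rhombus and two triangles, which form an equilateral triangle of side two.
\end{example}

The metric $d$ is not continuous in $Z$ in general, because a core may contain
a thin staircase that is longer than the segment it approximates. The following
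conditions rule this out. Call a class \emph{trivial} if it is a single point
of the circle.

\begin{definition}
The path $Z=(x,y)$ is \emph{generic} if
\begin{enumerate}
\item[(G1)] no two distinct points of the circle lie in the same $x$-class and
also in the same $y$-class, and
\item[(G2)] only countably many points have both classes nontrivial.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:cont}
If $Z_n\to Z$ uniformly and $Z$ is generic, then for either norm
$(K(Z_n),d,\gamma)$ converges to $(K(Z),d,\gamma)$.
\end{theorem}

The space $\bK$ of Theorem \ref{thm:main} is $K(\bZ)$.

\section{Proofs of Theorems \ref{thm:cont} and \ref{thm:main}}\label{sec:proof}

The plan is as follows. Medians give a correspondence between $K_n=K(Z_n)$ and
$K=K(Z)$ that nearly preserves both tree metrics. Semicontinuity of length then
bounds distances in $K_n$ from below. For the upper bound we must copy a path
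from $K$ to $K_n$ without making it longer. Where the path moves in only one
tree, \eqref{eq:lip} is enough. Where it moves in both, genericity places it in
a flat rectangle, and rectangles persist in $K_n$.

Put $\varepsilon_n=\sup|Z_n-Z|$, and write $d_n$ for the metric of $K_n$. Say
that points of $K$ and $K_n$ \emph{correspond} if they are the medians of the
points of the two loops at the same three times. By Lemma \ref{lem:core}(3)
this is a correspondence, and it matches the loops. For $P\in K$, let $P^n$ be
a corresponding point of $K_n$.

\begin{lemma}\label{lem:corr}
The correspondence changes the two tree distances and the two heights by
$O(\varepsilon_n)$, uniformly.
\end{lemma}

\begin{proof}
The claim is clear for points of the loops. Let $m$ be the median of
$v_1,v_2,v_3$ in a tree with metric $D$. For any point $v$,
\begin{align*}
D(v,m)&=\tfrac12\max_{i<j}\big(D(v,v_i)+D(v,v_j)-D(v_i,v_j)\big)\\
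&=\max_i\big(D(v_i,v)-D(v_i,m)\big).
\end{align*}
The first formula controls the distance from a point of the loop to a median.
The second then controls the distance between two medians. Heights are
distances to $\gamma(0)$.
\end{proof}

\begin{lemma}\label{lem:lower}
For $P,Q\in K$ we have $\liminf d_n(P^n,Q^n)\ge d(P,Q)$.
\end{lemma}

\begin{proof}
Take nearly shortest paths $\sigma_n$ from $P^n$ to $Q^n$, parametrized by
$[0,1]$ at constant speed. By \eqref{eq:lip} they are uniformly Lipschitz for
$\rho$. Transfer them to $K$ by the correspondence. By Lemma \ref{lem:corr} and
the Arzel\`a--Ascoli argument, every subsequence has a further subsequence
converging uniformly to a path $\sigma$ from $P$ to $Q$, with
$h\circ\sigma_n\to h\circ\sigma$. Length in the plane is lower semicontinuous.
\end{proof}

Set $\bar d(P,Q)=\limsup d_n(P^n,Q^n)$. This is a pseudometric on $K$, and
$\bar d\le\rho$ by \eqref{eq:lip} and Lemma \ref{lem:corr}.

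\begin{lemma}\label{lem:rect}
Suppose that $P=(a,c)$, $Q=(a',c')$, $(a,c')$ and $(a',c)$ all lie in $K$. Then
\begin{align*}
\bar d(P,Q)\le\|h(P)-h(Q)\|
&+\big(d_x(a,a')-|x(a)-x(a')|\big)\\
&+\big(d_y(c,c')-|y(c)-y(c')|\big).
\end{align*}
\end{lemma}

\begin{proof}
If $a=a'$ or $c=c'$, this is the bound $\bar d\le\rho$. Otherwise, join $P^n$
to $(a,c')^n$ and join $(a',c)^n$ to $Q^n$ by paths as in Lemma
\ref{lem:core}(1). Along each path the first coordinate moves by
$O(\varepsilon_n)$. The second coordinates cover two arcs whose intersection
$J$ contains all but $O(\varepsilon_n)$ of each. The slice of $K_n$ over a point
of $J$ is connected and meets both paths. So it contains the arc $I$ obtained by
trimming $O(\varepsilon_n)$ from both ends of the arc between the first
coordinates of $P^n$ and $Q^n$. Thus $I\times J\subset K_n$, and two opposite
corners of this rectangle are within $O(\varepsilon_n)$ of $P^n$ and $Q^n$.

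An arc in a rooted tree first descends and then ascends. So it consists of a
piece on which the height is monotone and makes its whole net change, and a
leftover piece at one end. Cross $I\times J$ by running through the leftover
pieces one coordinate at a time, and through the two monotone pieces
simultaneously at constant speeds. The length of this path is the right side of
the inequality, up to $O(\varepsilon_n)$.
\end{proof}

\begin{lemma}\label{lem:star}
Let $P=(a,c)\in K$ lie off the loop. If $Q=(a',c')\in K$ is close enough to
$P$, then $(a,c')$ and $(a',c)$ lie in $K$.
\end{lemma}

\begin{proof}
Suppose that points $(a_k,c_k)\in K$ tend to $P$ and that $(a,c_k)\notin K$.
Choose preimages $z_k\in\DD$ of these points. We may assume that $z_k\to z$.
Then $z$ maps to $P$, so it lies in the open disk.

The hulls $\pi_x^{-1}(a)\ni z$ and $\pi_y^{-1}(c_k)\ni z_k$ are disjoint. The
segment from $z$ to $z_k$ leaves the first through a chord with ends in one
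$x$-class, and enters the second through a chord with ends in one $y$-class.
Along a subsequence these two chords converge to chords through $z$. If the
limits were distinct they would cross transversally, and so would the chords
for large $k$, which is impossible. So the limits coincide, contradicting (G1).
The other corner is treated in the same way.
\end{proof}

\begin{lemma}\label{lem:upper}
We have $\bar d\le d$.
\end{lemma}

\begin{proof}
Let $\sigma\colon[0,1]\to K$ have finite length. Parametrize it so that its
heights $\xi(t)$ and $\eta(t)$ in the two trees are Lipschitz. By
\eqref{eq:tree}, $\sigma$ is then Lipschitz for $\rho$. We claim that for
almost every $t$, as $t'\to t$,
\begin{equation}\label{eq:local}
\bar d(\sigma(t),\sigma(t'))\le
\|h(\sigma(t'))-h(\sigma(t))\|+o(|t'-t|).
\end{equation}

Let $\xi$ and $\eta$ be differentiable at $t\in(0,1)$. By \eqref{eq:tree}, the
two tree distances between $\sigma(t)$ and $\sigma(t')$ are
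$|\xi(t')-\xi(t)|$ and $|\eta(t')-\eta(t)|$, up to $o(|t'-t|)$. If $\xi'(t)=0$
or $\eta'(t)=0$, then \eqref{eq:local} follows from $\bar d\le\rho$.

Suppose that both derivatives are nonzero, and write $\sigma(t)=(a,c)$. Then
$a$ is not the root, as $\xi$ has no minimum at $t$. On one side of $t$ we have
$\xi>\xi(t)$, so the path enters the strict descendants of $a$. Hence the class
$a$ contains both ends of an excursion of $x$ and is nontrivial. The same holds
for $c$. By (G2), only countably many points of the loop have this property.
Each of them is visited with nonzero derivative only at isolated times. So,
apart from countably many $t$, the point $\sigma(t)$ lies off the loop, and
\eqref{eq:local} follows from Lemmas \ref{lem:star} and \ref{lem:rect}.

By \eqref{eq:local}, the Lipschitz function $t\mapsto\bar d(\sigma(0),\sigma(t))$
has derivative at most $\|(h\circ\sigma)'(t)\|$ almost everywhere. Integrating
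shows that $\bar d(\sigma(0),\sigma(1))$ is at most the length of $\sigma$.
\end{proof}

Lemmas \ref{lem:lower} and \ref{lem:upper} give $d_n(P^n,Q^n)\to d(P,Q)$. By
\eqref{eq:lip}, Lemma \ref{lem:corr} and the compactness of $K$, the
convergence is uniform. This proves Theorem \ref{thm:cont}.

We turn to the Brownian excursion $\bZ=(x,y)$.

\begin{lemma}\label{lem:brown}
Almost surely $\bZ$ is generic, and every $x$-class and $y$-class has at most
three points. There are infinitely many $x$-classes with three points, and each
of their points has trivial $y$-class.
\end{lemma}

\begin{proof}
The classes of the point $0$ are trivial. By absolute continuity we may
therefore replace $\bZ$ by a Brownian motion. The local minima of $x$ have
distinct values, and so do those of $y$. Hence a class has at most three
points, and each local minimum of $x$ is the middle point of such a class.

A point with nontrivial $x$-class is a local minimum of $x$ on at least one
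side. The process $x+y\omega$ is an isotropic Brownian motion, and the quadrant
corresponds to a sector of angle $\pi/3$. Almost surely there is no time after
which (or before which) a planar Brownian motion stays for a while in a sector
of angle less than $\pi/2$ with its tip at the current position \cite{Bu,Sh}.
So no time is a local minimum of $x$ and of $y$ on the same side. This gives
(G1).

For (G2) it remains to consider opposite sides. Fix $\varepsilon>0$. Call $s$
\emph{bad} if $x\ge x(s)$ on $[s-\varepsilon,s]$ and $y\ge y(s)$ on
$[s,s+\varepsilon]$. Let $I$ be an interval of length $\delta<\varepsilon/2$,
and let $R$ be the oscillation of the path on $I$. Suppose that $I$ contains a
bad time. Then $x$, run backwards from the left end of $I$, does not drop by
more than $R$ during time $\varepsilon/2$. Neither does $y$, run forwards from
the right end. Given $R$, these two events are independent and each has
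probability $O(R)$. As $\EE R^2=O(\delta)$, the expected number of intervals of
a $\delta$-grid on $[0,1]$ that contain a bad time is bounded. By Fatou's lemma
there are finitely many bad times. Letting $\varepsilon\to0$ and exchanging $x$
with $y$ gives (G2).

Finally let $s_1<s_2<s_3$ be an $x$-class. We know that $y$ has no one-sided
local minimum at $s_2$, on the right of $s_1$, or on the left of $s_3$. The
time $s_3$ is one of countably many stopping times: it is the first time after
a rational $r$ at which $x$ returns to its minimum over a rational interval
$[r',r]$. By the strong Markov property, $y$ has no local minimum on the right
of $s_3$. Time reversal handles the left of $s_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Both convergence statements follow from Theorems \ref{thm:walk} and
\ref{thm:cont}, Proposition \ref{prp:dual} and Lemma \ref{lem:brown}. The two
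limit metrics are bi-Lipschitz equivalent by \eqref{eq:lip}. From now on we use
the Euclidean norm.

(1) A Gromov--Hausdorff limit of CAT(0) spaces is CAT(0) \cite[II.3]{BH}. The
fibers of $\DD\to\bK$ are compact and convex. By (G1) each meets the circle at
most once, so $\gamma$ is injective. Regard $\DD$ as part of a sphere, and let
the remaining points be singleton classes. Moore's theorem \cite{M} says that
the quotient of a sphere by a nontrivial closed equivalence relation with
connected, nonseparating classes is a sphere. In our quotient $\gamma$ is a
Jordan curve and the complement of $\DD$ is one of its sides. So $\bK$ is the
closure of the other side, and it is a disk by the Schoenflies theorem.

(2) Let $P=(a,c)$ be an interior point. Let $A\subset\cT_x$ and $C\subset\cT_y$
be the two slices through $P$. The tree $A$ is spanned by the images of the
points of the class $c$, of which there are at most three. None of these images
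is $a$, since $P$ is off the loop. So near $a$ the tree $A$ consists of two or
three \emph{legs}. The same holds for $C$ near $c$.

By Lemmas \ref{lem:star} and \ref{lem:core}(2), a neighborhood of $P$ consists
of these legs and some of the \emph{quadrants} formed by a leg of $A$ and a leg
of $C$. As $\bK$ is a surface, the quadrants form a single cycle through all the
legs. So there are four quadrants, or there are six and both slices have three
legs. Near $P$ each leg ascends or descends, and at most one leg of each slice
descends. The map $h$ identifies a quadrant with a Euclidean sector. Its angle
is $\pi/3$ if both legs ascend or both descend, and $2\pi/3$ otherwise.

With four quadrants the total angle is $2\pi$ unless all four legs ascend. That
would give $4\pi/3$, which is impossible in a CAT(0) space.

With six quadrants, $a$ and $c$ are branch points, so each slice has exactly
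one descending leg. Let $[s,t]$ and $[u,v]$ be the smallest intervals
containing the classes $a$ and $c$. They overlap, since the two hulls meet.
Neither contains the other, since both slices descend. So they interlace, and
the chords belonging to points just below $a$ and just below $c$ cross. Hence
the two descending legs bound a quadrant. The total angle is then
$4\cdot\frac\pi3+2\cdot\frac{2\pi}3=\frac{8\pi}3$.

In both cases a neighborhood of $P$ is a Euclidean cone, so the cone points are
isolated. To see that there are infinitely many, take an $x$-class
$a=\{s_1,s_2,s_3\}$. The $s_i$ have trivial $y$-classes, so no $\pi_y(s_i)$
lies on the arc between the other two. Let $c$ be their median. Then $(a,c)$ is
an interior point, and its slice $C$ has three legs.

Across a leg, $h$ either continues isometrically or folds along a line of
direction $1$ or $\omega$. The reflections in these lines preserve
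$\operatorname{Re}(dz^3)$. Orient $\bK$, and put $\varphi=dh^3$ where $h$
preserves orientation and $\varphi=d\bar h^3$ where it reverses orientation.
These pieces fit together to a holomorphic cubic differential on the flat part,
with $|\varphi|^{2/3}$ equal to the metric. At a cone point of angle $8\pi/3$
it extends with a simple zero.

(3) The interior has dimension two by (2). On compact subintervals of $(0,1)$
the loop is H\"older continuous of every exponent less than $1/2$, so its image
has dimension at most two.

For a time interval $I$, consider the pairs formed by an excursion interval of
$x$ above the level $u$ and an excursion interval of $y$ above the level $v$.
Let $\nu_I(u,v)$ count the pairs that interlace and lie in $I$, and put
$S(I)=\iint\nu_I(u,v)\,du\,dv$. For almost all $(u,v)$, distinct pairs give
distinct points of $h^{-1}(u+v\omega)$. As $h$ is $1$-Lipschitz, the area of
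$\bK$ is at least $\frac{\sqrt3}2S(I)$. So it suffices to show that
$S=S([0,1])$ is almost surely infinite for Brownian motion.

Cutting $[0,1]$ into $k$ equal parts and using Brownian scaling, we see that
$S$ is at least the average of $k$ independent copies of $S$. By the law of
large numbers $S\ge\EE S$ almost surely, so $S$ is a constant in $[0,\infty]$.
If this constant were finite, we would have
$S=S([0,\frac12])+S([\frac12,1])$ almost surely. But this equality fails on the
event, of positive probability, that the path is close to the one which raises
$x$, raises $y$, lowers $x$ and lowers $y$ in four equal steps.
\end{proof}

\section{Application to promotion}\label{sec:prom}

Let $b\ge2$ be arbitrary, and let $\alpha_1,\dots,\alpha_{b-1}$ be the rows of
the Cartan matrix. For a path $f=(f_1,\dots,f_{b-1})$ starting at $0$, the
\emph{Pitman transforms} of Biane, Bougerol and O'Connell \cite{BBO} are
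\[
(\mathcal P_if)(t)=f(t)-\Big(\min_{s\le t}f_i(s)\Big)\alpha_i .
\]
Let $\mathcal P$ be their composite along a reduced word for the longest
permutation in $S_b$. It sends the path of a word to the path of the highest
weight word in the same crystal component \cite{BBO}. Rectification of a skew
standard tableau has this same effect on the word recording the rows of its
entries \cite{vL}.

For $s\le t$ put $\delta_Z(s,t)=\mathcal P\big(Z(s+\cdot)-Z(s)\big)(t-s)$. Let
$*$ reverse the order of the coordinates, and define
\begin{equation}\label{eq:flow}
(\Theta_tZ)(u)=
\begin{cases}
\delta_Z(t,t+u)&\text{if }t+u\le1,\\
\delta_Z(t+u-1,t)^*&\text{if }t+u>1.
\end{cases}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
We first show that for integers $0\le j,k\le N$,
\begin{equation}\label{eq:disc}
Z_{p^j(T)}(k/N)=(\Theta_{j/N}Z_T)(k/N).
\end{equation}
If $j+k\le N$, the first $k$ entries of $p^j(T)$ are the rectification of the
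entries $j+1,\dots,j+k$ of $T$, and \eqref{eq:disc} follows. For the other
case, recall that in a rectangle the last $N-k$ entries rectify to the rotated
complement of the shape of the first $k$. Applying this to $p^j(T)$ and using
$p^N=1$ gives
\[
Z_{p^j(T)}(k/N)^*=Z_{p^{j+k-N}(T)}(1-k/N).
\]
By the first case, the right side is $\delta_{Z_T}((j+k-N)/N,\,j/N)$.

The map $\mathcal P$ is Lipschitz for the uniform norm and commutes with
scaling. So if $n^{-1/2}Z_{T_n}\to Z$ and $j/N\to t$, then \eqref{eq:disc}
gives $n^{-1/2}Z_{p^j(T_n)}\to\Theta_tZ$ uniformly. On the set of all
subsequential limits $Z$, the identities $p^ip^j=p^{i+j}$ and $p^N=1$ therefore
pass to $\Theta$. So does the invariance of the uniform measure under $p$.
Together with Theorem \ref{thm:walk} this proves the statements for general
$b$.

If $b=3$, then $\bZ$ and $\Theta_t\bZ$ are both almost surely generic. The last
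statement follows by applying Theorem \ref{thm:cont} to the two sides of
\eqref{eq:ppr}.
\end{proof}

\subsection{Enumeration of web vertices}

Promotion reduces the size of a web to a statistic of one step of its path. Let
$V(T)$ be the number of internal vertices of the web of $T$. Let $\tau$ be the
first positive integer such that the first coordinate of $Z_T(\tau/N)$
vanishes, and let $\ell(T)$ be the second coordinate at that time.

\begin{proposition}\label{prp:strips}
For $T$ of shape $(n,n,n)$ we have
\[
3V(T)=\sum_{j=0}^{N-1}\big(2\ell(p^j(T))-1\big).
\]
\end{proposition}

\begin{proof}
A \emph{strip} is a maximal straight row of triangles in $\Delta(T)$. It is
dual to a path in the web that turns left and right alternately, that is, to a
cut in the sense of \cite[Section 3]{PPR}. Each triangle lies in three strips,
counted with multiplicity. No strip closes up, since its midline would be a
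closed geodesic in a CAT(0) space.

A strip begins and ends at sinks, so it has an odd number of triangles. Hence
it begins with a left turn at exactly one of its two ends. It follows that
$3V(T)$ is the sum of the lengths of the left cuts from the $N$ boundary
vertices. By \eqref{eq:ppr}, it remains to show that the left cut from vertex
$1$ has $2\ell(T)-1$ triangles.

This cut follows the first chord $(1,\tau)$. The second chords crossing it are
those that begin before $\tau$ and end after $\tau$, and there are $\ell(T)-1$
of them. In the proof of Proposition \ref{prp:dual}, they give a straight row
of $\ell(T)-1$ rhombi, which is completed by the triangle at $\tau$.
\end{proof}

Let $f^\lambda$ count the standard tableaux of shape $\lambda$. Suppose that
the first $\tau$ entries of $T$ occupy the shape $(k,k,k-c)$, so that
$\ell(T)=c$. The entries $2,\dots,\tau-1$ then give an arbitrary tableau of
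shape $(k-1,k-1,k-c)$, and the entries after $\tau$ fill the complement of
$(k,k,k-c)$. For uniform $T$ we obtain
\begin{equation}\label{eq:mean}
\EE V=n(2\,\EE\ell-1),\qquad
\mathbb P(\ell=c)=\sum_{k=c}^n
\frac{f^{(k-1,k-1,k-c)}\,f^{(n-k+c,n-k,n-k)}}{f^{(n,n,n)}} .
\end{equation}

\begin{example}
For $n=3$, the values $\ell=1,2,3$ occur $29$, $11$ and $2$ times, so
$\EE V=36/7$. This agrees with a direct count: there are $12$, $18$, $9$ and
$3$ webs with $3$, $5$, $7$ and $9$ internal vertices.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $\lambda$ have $m$ boxes and row differences $(0,c)$ or $(c,0)$. By the
hook length formula,
\[
3^{-m}f^\lambda=\frac{27(c+1)(c+2)}{(m+1)(m+2)(m+3)}\cdot
\frac{(m+3)!\;3^{-m-3}}{(\lambda_1+2)!\,(\lambda_2+1)!\,\lambda_3!}.
\]
The last factor is a trinomial probability. Put $\kappa=81\sqrt3/(2\pi)$.
Stirling's formula gives
\[
3^{-m}f^\lambda\sim\kappa\,(c+1)(c+2)\,m^{-4}e^{-c^2/m}
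\]
as $m\to\infty$ with $c^2/m$ bounded. It also gives the uniform bound
$C(c+1)^2(m+1)^{-4}e^{-c^2/(C(m+1))}$ for some constant $C$.

In \eqref{eq:mean} the two shapes in the numerator have sizes $m$ and $m'$ with
$m+m'=N-2$, and $m$ runs through a residue class modulo $3$. The uniform bound
gives
\[
\mathbb P(\ell=c)=O\big(c^{-2}e^{-c^2/(C'n)}\big)
\]
for some constant $C'$. It also shows that when $c\to\infty$ and $c^2/n\to0$,
only the terms in which $m$ or $m'$ is of order $c^2$ matter. The terms with
$m$ of this order contribute asymptotically
\[
\frac19\cdot\frac{c^2}2\cdot\frac13
\int_0^\infty\kappa c^2m^{-4}e^{-c^2/m}\,dm
=\frac{\kappa}{27c^2}=\frac{3\sqrt3}{2\pi c^2},
\]
and those with $m'$ of this order contribute the same. Hence
$\mathbb P(\ell=c)\sim3\sqrt3/(\pi c^2)$ in this range. Multiplying by $c$ and
summing gives $\EE\ell\sim\frac{3\sqrt3}{\pi}\log\sqrt n$, and the theorem
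follows from \eqref{eq:mean}.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

We have constructed a limiting surface only for three rows. For $b\ge4$,
Theorem \ref{thm:flow} gives the limit of promotion but no picture to rotate,
and it does not bear on the problem of constructing webs in higher rank. For
$b=4$ one could ask for the limit of the webs of Gaetz, Pechenik, Pfannerer,
Striker and Swanson \cite{GPPSS}. There the answer may depend on which web is
chosen in each move-equivalence class.

The other rank two spiders seem closer. The metric on $K(Z)$ can be defined
with any angle $\pi/m$ in place of $\pi/3$, and the count of quadrants in
Section \ref{sec:proof} then gives cone angles $2\pi+2\pi/m$. We expect random
$B_2$ and $G_2$ webs to converge to the disks with $m=4$ and $m=6$, which would
carry quartic and sextic differentials. The missing step is an analogue of
Proposition \ref{prp:dual}.

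Chen and Miermont \cite{CM} proved that long Brownian bridges in hyperbolic
space converge to the continuum random tree. It is natural to conjecture that
long Brownian bridges in $SL_3(\mathbb R)/SO(3)$ converge in the same way to
the boundary loop of $\bK$. Finally, Theorem \ref{thm:count} concerns the mean
of $V$. We expect, but have not proved, that $V/(n\log n)$ converges in
probability to the same constant.

\end{document}
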